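\documentclass[oneside]{amsart}

\usepackage{amsmath,amssymb}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{remark}
\newtheorem{exmp}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\RP}{\mathbb{R}P}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Hh}{\mathcal{H}}
\newcommand{\oM}{\overline{\mathcal{M}}}
\newcommand{\MU}{\mathrm{MU}}
\newcommand{\GW}{\mathrm{GW}}
\newcommand{\Ob}{\mathrm{Ob}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\vir}{\mathrm{vir}}
\newcommand{\pt}{\mathrm{pt}}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\Hom}{Hom}

\begin{document}

\title[Cobordism-valued Gromov-Witten invariants]{Cobordism-valued Gromov-Witten invariants are stronger than rational ones}
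\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct infinitely many smooth projective varieties which are diffeomorphic, have homotopic almost complex structures, and have the same rational Gromov-Witten invariants in every genus, but which are pairwise distinguished by their genus zero cobordism-valued Gromov-Witten invariants. In particular, no two are symplectic deformation equivalent. We also construct non-zero cobordism-valued Gromov-Witten invariants which vanish in the integral Chow ring, in $K$-theory, and in the Morava $K$-theories up to any prescribed height.
\end{abstract}

\maketitle

\section{Introduction}

Kontsevich \cite[Section 1.5]{Kontsevich} suggested that Gromov-Witten theory should take its values in complex cobordism. With rational coefficients, this theory was worked out by Coates and Givental \cite{CoatesGivental}, who expressed it in terms of the usual cohomological invariants. Integral versions are more recent. They are due to Bai and Xu \cite{BaiXu} in homology, to Abouzaid, McLean and Smith \cite{AMS} in complex and Morava $K$-theories, and to Abouzaid and Bai \cite{AbouzaidBai} in complex cobordism itself. Ellis-Bloor \cite{EllisBloor} calculated the integral cobordism-valued invariants of a point in genus zero, together with their images in the Chow ring and in $K$-theory.

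This paper addresses the basic question about the integral theory: can it tell apart two varieties which topology and rational Gromov-Witten theory cannot? We show that it can. We then show that a cobordism-valued invariant can carry information which is lost in both the Chow ring and $K$-theory.

All varieties are over $\C$. By the \textit{rational Gromov-Witten invariants} of a smooth projective variety $X$, we mean all of the numbers
\begin{equation} \label{Rational}
\int_{[\oM_{g,n}(X,\beta)]^{\vir}} \gamma \cdot \prod_{i=1}^{n} \psi_{i}^{d_{i}}\,\ev_{i}^{*}\alpha_{i} \in \Q,
\end{equation}
where $\beta \in H_{2}(X;\Z)$, $\alpha_{i} \in H^{*}(X;\Q)$, and $\gamma$ is either $1$ or, if $2g-2+n > 0$, any rational cohomology class pulled back from $\oM_{g,n}$. We write
\begin{equation*}
\GW^{X}_{g,n,\beta} \in \MU_{*}(X^{n})
\end{equation*}
for the cobordism-valued invariants of \cite{AbouzaidBai}. A diffeomorphism $\phi \colon X \to X'$ is a \textit{symplectic deformation equivalence} if the pullback of a K\"ahler form on $X'$ can be joined to a K\"ahler form on $X$ by a path of symplectic forms. Such a map preserves both kinds of invariants.

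\begin{thm} \label{MainTheorem}
There are smooth projective varieties $X_{1},X_{2},X_{3},\dots$, of dimension $15$ and with fundamental group $\Z/2$, with the following properties for all $i \neq j$.
\begin{enumerate}
\item There is a diffeomorphism $X_{i} \to X_{j}$ which identifies the almost complex structures up to homotopy, and identifies all rational Gromov-Witten invariants.
\item No such diffeomorphism identifies the cobordism-valued invariants $\GW_{0,1,\beta}$ for all $\beta$.
\end{enumerate}
In particular, no two of the $X_{i}$ are symplectic deformation equivalent.
\end{thm}

The use of rational Gromov-Witten invariants to distinguish diffeomorphic varieties goes back to Ruan \cite{Ruan}. The closest earlier use of torsion that we know of is the example in the introduction of \cite{AMS}, where torsion invariants constrain the action on cohomology of the symplectomorphisms of a product $Y \times S^{2}$.

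The classes which distinguish the varieties of Theorem \ref{MainTheorem} have non-zero image in integral homology. Our second theorem gives invariants for which this is not so. In the cases that we consider, the moduli space is a smooth projective variety, so the virtual class is defined already in the algebraic cobordism $\Omega^{*}$ of Levine-Morel \cite{AlgCob}, and can be mapped to the Chow ring and to algebraic $K$-theory.

\begin{thm} \label{SecondTheorem}
Let $p$ be an odd prime and let $h \ge 1$. There is a smooth projective variety $X$ and a curve class $\beta$ with the following properties.
\begin{enumerate}
\item All rational Gromov-Witten invariants of $X$ in non-zero curve classes vanish.
\item The space $\oM_{0,1}(X,\beta)$ is a smooth projective scheme. Its virtual class in algebraic cobordism maps to zero in the integral Chow ring, in $K$-theory, and in the Morava $K$-theories $K(1),\dots,K(h)$ at the prime $p$.
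\item The class $\GW^{X}_{0,1,\beta} \in \MU_{*}(X)$ is non-zero.
\end{enumerate}
\end{thm}

Thus $X$ contains a holomorphic sphere for every almost complex structure compatible with any symplectic deformation of its K\"ahler form, although its rational Gromov-Witten theory detects no curves at all.

\begin{rem}
Our constructions rely on finite fundamental groups, and we do not obtain simply connected examples. We also do not combine the two theorems. That is, we do not produce a pair of varieties which are distinguished in cobordism, but neither in integral homology nor in $K$-theory.
\end{rem}

\subsection{Calculations}

The following is the simplest case of the calculation behind Theorem \ref{MainTheorem}. Let $S$ be a K3 surface with an involution $\iota$ which acts by $-1$ on the holomorphic two-form and trivially on the Picard group, and let $C \subset S$ be a smooth rational curve. Let $Y \to B$ be a connected \'etale double cover of a smooth projective variety, with associated two-torsion line bundle $\chi$.

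\begin{exmp} \label{BasicExample}
Let $X = (S \times Y)/(\Z/2)$ and $D = (C \times Y)/(\Z/2)$. Then
\begin{equation*}
\GW^{X}_{0,1,[C]} = c_{1}(\chi) \cdot [D \to X].
\end{equation*}
\end{exmp}

This formula is obtained in the proof of Lemma \ref{KeyLemma}. On $S$ itself, the curve $C$ contributes nothing, since it does not survive a general deformation. On $X$, the obstruction spaces of the copies of $C$ form the line bundle $\chi$, whose first Chern class is torsion but non-zero. The identification of the obstruction bundle with the dual of the Hodge line is familiar from the Gromov-Witten theory of families of K3 surfaces, see Bryan-Leung \cite{BryanLeung} and Maulik-Pandharipande \cite{MaulikPandharipande}. The idea of using curves of negative virtual dimension to study families of symplectic forms is due to Kronheimer \cite{Kronheimer}.

\subsection{Outline of the proof}

We take $S$ to have Picard lattice $\Lambda = U \oplus E_{8}$. The isometry group $O(\Lambda)$ is infinite, but only the identity preserves the nef cone. If $K_{B}$ is sufficiently positive, then all rational invariants of $X$ in non-zero classes vanish. Moreover, surgery theory shows that a finite index subgroup of $O(\Lambda)$ is realized by diffeomorphisms of $X$. Thus neither topology nor rational Gromov-Witten theory sees the nef cone of $S$. The cobordism-valued invariants do see it, by Example \ref{BasicExample}.

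This gives infinitely many K\"ahler forms on $X$ which cannot be joined by symplectic paths, but they all differ by diffeomorphisms. To remove this ambiguity, we construct a $\P^{11}$-bundle $X_{L} \to X$ for each sufficiently divisible $L \in \Lambda$. Its topology depends, up to finite ambiguity, only on the $O(\Lambda)$-orbit of $L$. On the other hand, its cobordism-valued invariants record the position of $L$ relative to the nef cone. The varieties of Theorem \ref{MainTheorem} are the $X_{L}$ for infinitely many $L$ in one orbit.

For Theorem \ref{SecondTheorem}, we realize the flat bundle $V$ attached to a representation of a finite group as the obstruction bundle of a family of rational curves. We then choose $V$ so that its Euler class survives in cobordism and dies in the other theories. The passage from classifying spaces to Godeaux-Serre varieties follows Atiyah-Hirzebruch \cite{AtiyahHirzebruch} and Totaro \cite{Totaro}.

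\subsection{Organization}

Section \ref{Background} collects the properties of Gromov-Witten invariants that we use. In Section \ref{K3Section}, we construct $X$ and $X_{L}$ and calculate their invariants. Theorem \ref{MainTheorem} is proved in Section \ref{ProofSection}, and Theorem \ref{SecondTheorem} in Section \ref{KTheoryChow}. Appendix \ref{Appendix} contains the finiteness statements from topology which are needed in Section \ref{ProofSection}.

\section{Gromov-Witten invariants} \label{Background}

\subsection{Basic properties of the cobordism-valued invariants}

Let $(X,\omega)$ be a closed symplectic manifold of real dimension $2d$, and let
\begin{equation} \label{VirtualDim}
v = (1-g)(d-3)+c_{1}(X) \cdot \beta+n.
\end{equation}
For a compatible almost complex structure $J$, the space $\oM_{g,n}(X,J,\beta)$ has a global Kuranishi chart \cite{AMS,HirschiSwaminathan}. This presents it as a stably complex derived orbifold of real virtual dimension $2v$, whose bordism class over $X^{n}$ is unchanged when $(\omega,J)$ is deformed. Abouzaid and Bai construct a natural left inverse to the map from complex bordism to the bordism theory of such derived orbifolds, and applying it gives the following.

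\begin{thm}[Abouzaid-Bai \cite{AbouzaidBai}] \label{AB}
There are classes $\GW^{X}_{g,n,\beta} \in \MU_{2v}(X^{n})$ with the following properties.
\begin{enumerate}
\item They are preserved by symplectic deformation equivalences.
\item If $\oM_{g,n}(X,J,\beta)$ is empty for some compatible $J$, then $\GW^{X}_{g,n,\beta} = 0$.
\item Suppose that $X$ is a smooth projective variety, that $\oM = \oM_{g,n}(X,\beta)$ is smooth, and that its points have no automorphisms. Let $\Ob$ be the obstruction bundle. Then
\begin{equation*}
\GW^{X}_{g,n,\beta} = \ev_{*}\bigl(e(\Ob) \cap [\oM]\bigr),
\end{equation*}
where $e$ is the top Chern class in complex cobordism.
\end{enumerate}
\end{thm}

Property (3) expresses the fact that the map applied is a left inverse. Indeed, in this case the derived orbifold is the zero section of $\Ob$, which is bordant to the zero locus of a transverse section. Since we use only these three properties, the choice of left inverse plays no role below. In the situation of (3), the top Chern class $e(\Ob) \in \Omega^{*}(\oM)$ is the virtual class in algebraic cobordism, see \cite{Shen}.

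\subsection{Vanishing of rational invariants} \label{VanishingSection}

The invariants \eqref{Rational} are also preserved by symplectic deformation equivalences. We use two standard criteria for the rational virtual class to vanish, for $\beta \neq 0$.
\begin{itemize}
\item[--] \textit{Dimension}: The virtual class of $\oM_{g,n}(X,\beta)$ is pulled back from that of $\oM_{g,0}(X,\beta)$ \cite{Behrend}. Hence it vanishes for all $n$ if \eqref{VirtualDim} is negative for $n = 0$.
\item[--] \textit{Two-forms}: Let $\sigma$ be a holomorphic two-form on $X$. If the contraction of $\sigma$ with $df$ is not identically zero for any stable map $f$ of class $\beta$, then the virtual class vanishes, by Kiem-Li \cite[Section 6]{KiemLi}.
\end{itemize}

Throughout, $\P(E)$ denotes the bundle of lines in $E$.

\section{A family of K3 surfaces} \label{K3Section}

\subsection{The fourfold $X$}

Let $S$ be a K3 surface whose Picard lattice $\Lambda$ is $U \oplus E_{8}$, the even unimodular lattice of signature $(1,9)$. We recall its geometry from Nikulin \cite{Nikulin}. It has an elliptic fibration with a section and a fiber of type $II^{*}$. The section and the nine components of this fiber are smooth rational curves $C_{1},\dots,C_{10}$, which form a basis of $\Lambda$ and generate the cone of effective curves. Their dual graph is the tree $T_{2,3,7}$, which has no non-trivial automorphism. Let $A_{1},\dots,A_{10} \in \Lambda$ be the dual basis, so that
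\begin{equation*}
A_{j} \cdot C_{i} = \delta_{ij},
\end{equation*}
and the $A_{j}$ generate the nef cone.

\begin{lem} \label{Chamber}
The group $O(\Lambda)$ is infinite, and the identity is its only element which preserves the nef cone.
\end{lem}
\begin{proof}
The reflections in the components of the fiber of type $II^{*}$ generate an affine Weyl group. An isometry preserving the nef cone permutes the $C_{i}$, and so is given by an automorphism of their dual graph.
\end{proof}

Let $\iota$ be the fiberwise inversion of $S$. It acts by $-1$ on $H^{0}(S,K_{S})$. By Lemma \ref{Chamber} it acts trivially on $\Lambda$, and hence preserves each $C_{i}$. It acts by $-1$ on the transcendental lattice $\Lambda^{\perp}$.

Let $\Z/2$ act on $\P^{5} \times \P^{1}$ by changing the sign of three of the coordinates of $\P^{5}$. The fixed locus has dimension three, and the invariant forms of bidegree $(4,2)$ have no base points. Hence four general such forms cut out a smooth surface $Y$ on which $\Z/2$ acts freely. By the Lefschetz theorem $Y$ is simply connected, so $B = Y/(\Z/2)$ has fundamental group $\Z/2$. Since $K_{Y} = \Oo(10,6)$, we have that
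\begin{equation} \label{KB}
K_{B} \cdot C \ge 3 \quad \text{for every curve } C \subset B.
\end{equation}
Let $\mu \in H^{2}(B;\Z)$ be the pullback of the point class of $\P^{1}$. It is not torsion, and $\mu^{2} = 0$. Let $\chi$ be the flat line bundle on $B$ given by the sign character. Then $c_{1}(\chi)$ generates the torsion subgroup of $H^{2}(B;\Z)$, which has order two. Define
\begin{equation*}
X = (S \times Y)/(\Z/2), \qquad q \colon X \to B.
\end{equation*}
This is a smooth projective fourfold with fundamental group $\Z/2$.

We identify $H^{*}(X;\Q)$ with the invariant part of $H^{*}(S \times Y;\Q)$. In particular, it contains the rings $H^{*}(B;\Q)$ and
\begin{equation*}
R = \Q \oplus \Lambda_{\Q} \oplus \Q \cdot \pt \subset H^{*}(S;\Q),
\end{equation*}
and $H^{2}(X;\Q) = \Lambda_{\Q} \oplus H^{2}(B;\Q)$. The divisor $D_{i} = (C_{i} \times Y)/(\Z/2)$ has rational class $C_{i}$. Using these divisors, we regard each element of $\Lambda$ as a line bundle on $X$. The $A_{j}$ are then nef on $X$, and $c_{1}(X) = -K_{B}$ rationally.

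\begin{lem} \label{VanishingX}
For $\beta \neq 0$ and all $g$ and $n$, the rational virtual class of $\oM_{g,n}(X,\beta)$ is zero.
\end{lem}
\begin{proof}
We may assume that $\beta$ is effective. If $q_{*}\beta \neq 0$, then by Equation \ref{KB} the virtual dimension for $n = 0$ is at most $1-g-3 < 0$.

If $q_{*}\beta = 0$, then every stable map lies in a fiber of $q$, and has exactly two lifts to $S \times Y$. Hence $\oM_{g,n}(X,\beta)$ has an \'etale double cover by a union of spaces $\oM_{g,n}(S \times Y,(\beta',0))$ with $\beta' \neq 0$, compatibly with the obstruction theories. The virtual classes of these spaces vanish by the second criterion of Section \ref{VanishingSection}, applied to the two-form of $S$.
\end{proof}

\subsection{The projective bundles $X_{L}$}

Set $A_{0} = 0$ and $A_{11} = A_{1}+A_{2}$, and let $\bar A = \frac{1}{12}\sum_{j=0}^{11} A_{j}$. Observe that
\begin{equation} \label{Balanced}
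A_{j} \cdot C_{i} \in \{0,1\} \quad \text{for all } 0 \le j \le 11 \text{ and } 1 \le i \le 10.
\end{equation}
The classes $e^{A_{0}},\dots,e^{A_{10}}$ form a basis of $R/(\Q \cdot \pt)$. Moreover,
\begin{equation*}
e^{A_{11}}-e^{A_{1}}-e^{A_{2}}+e^{A_{0}} = (A_{1} \cdot A_{2})\,\pt,
\end{equation*}
which is non-zero by the Hodge index theorem, since $A_{1}$ and $A_{2}$ are linearly independent nef classes. Thus the twelve classes $e^{A_{j}}$ form a basis of $R$, and so do the classes $e^{A_{j}-\bar A}$. It follows that there is an integer $N > 0$ such that each $L \in N\Lambda$ has a unique expression
\begin{equation} \label{m's}
L = \sum_{j=0}^{11} m_{j}\,e^{A_{j}-\bar A}, \qquad m_{j} \in \Z.
\end{equation}
For such $L$, we define
\begin{equation*}
E_{L} = \bigoplus_{j=0}^{11} \Oo_{X}(A_{j}+m_{j}\mu), \qquad \pi \colon X_{L} = \P(E_{L}) \to X.
\end{equation*}
Then $X_{L}$ is a smooth projective variety of dimension $15$, with fundamental group $\Z/2$. Let $f \in H_{2}(X_{L};\Z)$ be the class of a line in a fiber of $\pi$.

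The degree zero part of Equation \ref{m's} says that $\sum m_{j} = 0$, so $c_{1}(E_{L}) = 12\bar A$. The rational characteristic classes of the projective bundle are therefore the symmetric functions of the classes $x_{j} = A_{j}-\bar A+m_{j}\mu$. Since $\mu^{2} = 0$, they are determined by the formula
\begin{equation} \label{ChernCharacter}
\sum_{j=0}^{11} e^{x_{j}} = \sum_{j=0}^{11} e^{A_{j}-\bar A}(1+m_{j}\mu) = 12+c \cdot \pt+L\mu,
\end{equation}
where $c \in \Q$ does not depend on $L$. Setting $\xi = c_{1}(\Oo_{X_{L}}(1))+\bar A$, we have that
\begin{equation} \label{Ring}
H^{*}(X_{L};\Q) = H^{*}(X;\Q)[\xi]\Big/\prod_{j}(\xi+x_{j}), \qquad c(X_{L}) = c(X)\prod_{j}(1+\xi+x_{j}).
\end{equation}
In particular,
\begin{equation} \label{Segre}
\pi_{*}\xi^{11} = 1, \qquad \pi_{*}\xi^{12} = 0, \qquad \pi_{*}\xi^{13} = \frac{1}{2}\sum_{j} x_{j}^{2} = c \cdot \pt+L\mu.
\end{equation}

\subsection{The invariants of $X_{L}$}

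We begin with the rational invariants, which turn out to be topological.

\begin{prop} \label{RationalXL}
The rational Gromov-Witten invariants of $X_{L}$ vanish unless $\beta = df$ with $d \ge 0$. If $\beta = df$ and $\alpha_{i} = \xi^{k_{i}}\pi^{*}a_{i}$, then the invariant \eqref{Rational} is equal to
\begin{equation*}
\int_{X} a_{1} \dotsm a_{n} \cdot Q,
\end{equation*}
where $Q$ is a polynomial in the Chern classes of $X$ and the symmetric functions of the $x_{j}$, which depends only on $g$, $d$, $\gamma$, and the integers $d_{i}$ and $k_{i}$.
\end{prop}
\begin{proof}
An effective class which is not a multiple of $f$ has $\pi_{*}\beta \neq 0$. In this case we apply the virtual localization formula \cite{GraberPandharipande} to the torus which scales the summands of $E_{L}$. Its fixed locus in $X_{L}$ consists of twelve copies of $X$, and its one-dimensional orbits lie in fibers of $\pi$. The fixed loci in the moduli space are therefore indexed by graphs whose vertices $v$ carry classes $\beta_{v}$ on $X$, with $\sum_{v}\beta_{v} = \pi_{*}\beta$. Up to finite covers and automorphism factors, the virtual class of such a locus is the Gysin pullback, along diagonals of $X$, of the product of the classes $[\oM_{g_{v},n_{v}}(X,\beta_{v})]^{\vir}$. At least one $\beta_{v}$ is non-zero, so every contribution vanishes by Lemma \ref{VanishingX}.

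If $\beta = df$, then the moduli space is the bundle over $X$ associated to $\P(E_{L})$ with fiber $\oM_{g,n}(\P^{11},d)$. Its virtual class is the fiberwise virtual class capped with $e(\mathbb{E}^{\vee} \otimes T_{X})$, where $\mathbb{E}$ is the Hodge bundle. The class $\xi$ is one twelfth of the first Chern class of the relative tangent bundle. Hence pushing forward to $X$ gives a polynomial in the Chern classes of $X$, whose coefficients are $PGL_{12}$-equivariant integrals over $\oM_{g,n}(\P^{11},d)$. These are symmetric polynomials in the $x_{j}$.
\end{proof}

We now turn to the cobordism-valued invariants. Fix $1 \le i \le 10$, and let $E' \subset E_{L}$ be the sum of the summands with $A_{j} \cdot C_{i} = 1$. Its rank $a$ is one or two. By Equation \ref{Balanced}, the restriction of $E_{L}$ to the copy of $C_{i}$ in any fiber of $q$ is $\Oo(1)^{\oplus a} \oplus \Oo^{\oplus (12-a)}$. Let $\beta_{i}$ be the class of a section over this curve given by a line subbundle of degree one. These sections sweep out the subvariety
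\begin{equation*}
Z_{i} = \P(E' \vert_{D_{i}}) \subset X_{L},
\end{equation*}
which is a bundle over $B$ with fiber $C_{i} \times \P^{a-1}$.

\begin{lem} \label{KeyLemma}
We have that
\begin{equation*}
\GW^{X_{L}}_{0,1,\beta_{i}} = c_{1}(\chi) \cdot [Z_{i} \to X_{L}],
\end{equation*}
and this class is non-zero.
\end{lem}
\begin{proof}
Consider an unmarked genus zero stable map of class $\beta_{i}$. Its image in $X$ lies in a fiber of $q$, where it is an effective cycle of class $C_{i}$, and hence is the curve $C_{i}$ itself. Thus one component is a section over $C_{i}$, and all other components lie in fibers of $\pi$. The bundle $\Oo_{X_{L}}(1)$ has degree $-1$ on $\beta_{i}$, degree at least $-1$ on any section, and positive degree on any curve in a fiber of $\pi$. By stability there are no other components, and the map is one of the sections described above. In particular, it has no automorphisms.

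Let $C$ be such a section. Its normal bundle in $X_{L}$ is filtered by
\begin{equation*}
\Oo^{\oplus(a-1)} \oplus \Oo(-1)^{\oplus(12-a)}, \qquad N_{C_{i}/S} \cong \Oo(-2), \qquad \Oo^{\oplus 2},
\end{equation*}
coming from the fiber of $\pi$, from $S$, and from $B$ respectively. Hence $h^{0}$ of the normal bundle is at most $a+1$, which is the dimension of our family of sections. It follows that the moduli space is smooth, and that the evaluation map identifies $\oM_{0,1}(X_{L},\beta_{i})$ with $Z_{i}$.

The obstruction space is $H^{1}(C_{i},N_{C_{i}/S})$. By adjunction, there is an $\iota$-equivariant isomorphism
\begin{equation*}
H^{1}(C_{i},N_{C_{i}/S}) \cong H^{1}(C_{i},K_{C_{i}}) \otimes H^{0}(S,K_{S})^{\vee}.
\end{equation*}
The involution acts trivially on the first factor and by $-1$ on the second. Hence $\Ob$ is the pullback of $\chi$, and the formula follows from Theorem \ref{AB}.

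To see that the class is non-zero, map it to integral homology, cap it with $A_{i} \cdot c_{1}(\Oo_{X_{L}}(1))^{a-1}$, and push forward to $B$. This cohomology class has degree one on the fibers of $Z_{i} \to B$. The result is therefore $c_{1}(\chi) \cap [B]$, which is non-zero by Poincar\'e duality.
\end{proof}

\section{Symplectic deformation equivalence} \label{ProofSection}

\subsection{Distinguishing the varieties $X_{L}$}

\begin{prop} \label{Distinguish}
Let $L,L' \in N\Lambda$ be non-zero. Let $\phi \colon X_{L} \to X_{L'}$ be an orientation-preserving diffeomorphism which preserves the rational first Chern class, the rational Gromov-Witten invariants, and the classes $\GW_{0,1,\beta}$. Then $L$ and $L'$ are proportional.
\end{prop}
\begin{proof}
We use primes for objects on $X_{L'}$. The class $f$ has a non-zero rational invariant, namely
\begin{equation*}
\int_{[\oM_{0,2}(X_{L},f)]^{\vir}} \ev_{1}^{*}[\text{point}] \cdot \ev_{2}^{*}\xi^{11} = 1.
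\end{equation*}
By Proposition \ref{RationalXL}, applied to $\phi$ and $\phi^{-1}$, we get that $\phi_{*}f = f'$. The classes which vanish on $f$ are those pulled back from $X$. Hence $\phi^{*}$ restricts to an automorphism $u$ of $H^{2}(X;\Q)$ preserving the image of $H^{2}(X;\Z)$, and $\phi^{*}\xi' = \xi+y$ for some $y \in H^{2}(X;\Q)$.

Write an element of $H^{2}(X;\Q)$ as $x = s+b$, with $s \in \Lambda_{\Q}$ and $b \in H^{2}(B;\Q)$. By Equation \ref{Segre}, we have that
\begin{align}
\label{Quartic}
\int_{X_{L}} \xi^{11}x^{4} &= 6\,(s \cdot s)(b \cdot b), \\
\label{Cubic}
\int_{X_{L}} \xi^{12}x^{3} &= 0, \\
\label{Quadric}
\int_{X_{L}} \xi^{13}x^{2} &= c\,(b \cdot b)+2\,(L \cdot s)(\mu \cdot b).
\end{align}
Since $X$ has dimension four, replacing $\xi$ by $\xi+y$ does not change the left-hand side of Equation \ref{Quartic}. Hence $u$ preserves this quartic form. Comparing Equation \ref{Cubic} on the two varieties gives $\int_{X} yx^{3} = 0$ for all $x$. Both intersection forms in Equation \ref{Quartic} are non-degenerate, so $y = 0$. Since $c_{1}(X_{L}) = 12\xi-K_{B}$, it follows that $u(K_{B}) = K_{B}$.

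The pullback of $s \cdot s$ under $u$ is an irreducible quadratic form which divides $(s \cdot s)(b \cdot b)$. It vanishes at $K_{B}$, whereas $K_{B} \cdot K_{B} > 0$. Hence $u$ multiplies $s \cdot s$ by a scalar $\lambda$, and multiplies $b \cdot b$ by $\lambda^{-1}$. It then preserves the radicals of these two forms, so that $u = u_{S} \oplus u_{B}$. The image of $H^{2}(X;\Z)$ in $\Lambda_{\Q}$ is $\Lambda$, so $u_{S}$ preserves $\Lambda$. Taking determinants gives $\lambda = \pm 1$, and since $\Lambda$ has signature $(1,9)$, we have $\lambda = 1$. That is, $u_{S} \in O(\Lambda)$.

We now use the cobordism-valued invariants. By Lemma \ref{KeyLemma}, the invariant of $X_{L'}$ in the class $\phi_{*}\beta_{i}$ is non-zero. By Theorem \ref{AB}, this class is represented by a holomorphic stable map. As $A_{j}$ is nef on $X_{L'}$, we get that
\begin{equation*}
u_{S}(A_{j}) \cdot C_{i} = A_{j} \cdot \phi_{*}\beta_{i} \ge 0 \quad \text{for all } 1 \le i,j \le 10.
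\end{equation*}
Thus $u_{S}$ maps the nef cone of $S$ into itself. The same holds for $u_{S}^{-1}$, so $u_{S}$ is the identity by Lemma \ref{Chamber}. Finally, comparing the mixed terms of Equation \ref{Quadric} gives
\begin{equation*}
(L' \cdot s)(\mu \cdot b) = (L \cdot s)(\mu \cdot u_{B}b)
\end{equation*}
for all $s$ and $b$. Choosing $b$ with $\mu \cdot b \neq 0$ shows that $L'$ is a multiple of $L$.
\end{proof}

\subsection{Constructing the diffeomorphisms}

Since $\Lambda$ is unimodular, we have $H^{2}(S;\Z) = \Lambda \oplus \Lambda^{\perp}$. We extend each $w \in O(\Lambda)$ to a ring automorphism of $H^{*}(S;\Z)$ which is the identity on $\Lambda^{\perp}$ and on $H^{4}$. It commutes with $\iota^{*}$, and so $w \otimes 1$ is an automorphism of $H^{*}(X;\Q)$. This automorphism fixes the rational Chern classes and the orientation class of $X$. The following is proved in Appendix \ref{Appendix}.

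\begin{prop} \label{Diffeos}
There is a finite index subgroup $\Gamma \subset O(\Lambda)$ such that, for each $w \in \Gamma$, some diffeomorphism $h_{w}$ of $X$ has $h_{w}^{*} = w \otimes 1$ on $H^{*}(X;\Q)$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{MainTheorem}]
Fix $L \in N\Lambda$ with $L \cdot L > 0$. Its orthogonal complement is negative definite, so its stabilizer in $O(\Lambda)$ is finite. Hence there are $w_{1},w_{2},\ldots \in \Gamma$ such that no two of the classes $L_{i} = w_{i}L$ are proportional. Let $X_{i} = X_{L_{i}}$.

Pull back the bundle $X_{i} \to X$ along $h_{w_{i}}^{-1}$. By Equation \ref{ChernCharacter}, all of the resulting $\P^{11}$-bundles have the same rational characteristic classes as $X_{L}$. By Lemma \ref{Bundles}, after passing to a subsequence they are all smoothly isomorphic as $PU(12)$-bundles. We obtain diffeomorphisms
\begin{equation*}
\phi_{i} \colon X_{1} \to X_{i}
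\end{equation*}
which cover $h_{w_{i}}^{-1} \circ h_{w_{1}}$ and are projective linear on the fibers. Such a map preserves $f$, $\xi$, the symmetric functions of the $x_{j}$, and the rational Chern classes and orientation of $X$. By Proposition \ref{RationalXL}, it identifies all rational Gromov-Witten invariants.

By Equation \ref{Ring}, the almost complex structures on $X_{1}$ obtained by pulling back along the $\phi_{i}$ all have the same rational Chern classes. By Lemma \ref{AlmostComplex}, after passing to a further subsequence they are all homotopic. The maps $\phi_{j} \circ \phi_{i}^{-1}$ now prove part (1).

A diffeomorphism as in part (1) preserves the orientation and the Chern classes, so part (2) follows from Proposition \ref{Distinguish}. A symplectic deformation equivalence would satisfy part (1), and would identify the cobordism-valued invariants by Theorem \ref{AB}. Hence there is none.
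\end{proof}

\section{The Chow ring and $K$-theory} \label{KTheoryChow}

In this section we prove Theorem \ref{SecondTheorem}. The letters $X$, $Y$ and $B$ now denote new varieties.

\subsection{An Euler class}

Let $G = \Z/p^{2} \times (\Z/p)^{h+1}$. Let $\theta$ be a faithful character of the first factor, and define
\begin{equation*}
V = \theta^{p} \oplus \theta^{p} \oplus V', \qquad V' = \bigoplus_{\chi \neq 1} \chi,
\end{equation*}
where $\chi$ runs over the non-trivial characters of $(\Z/p)^{h+1}$. Let $r$ be the dimension of $V$. We need the abelian case of the character theory of Morava $E$-theory.

\begin{thm}[Hopkins-Kuhn-Ravenel \cite{HKR}] \label{HKR}
Let $E_{j}$ be Morava $E$-theory of height $j$ at $p$, and let $A$ be a finite abelian $p$-group. There is a non-zero $\Q$-algebra $F_{j}$ and an injective ring homomorphism from $E_{j}^{*}(BA)$ to the ring of $F_{j}$-valued functions on $\Hom(\Z_{p}^{j},A)$. The value at $\alpha$ of the Euler class of a character $\chi$ is zero if $\chi \circ \alpha$ is trivial, and is a unit otherwise.
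\end{thm}

We also recall the construction of Godeaux and Serre, in the form given in \cite[Proposition 6.6]{AtiyahHirzebruch}. For every $b \ge 3$, there is a smooth complete intersection $Y$ of dimension $b$, in the projective space of a representation of $G$, on which $G$ acts freely. The degrees of its equations may be taken as large as we wish. The quotient $B = Y/G$ has a $b$-connected map to $BG \times \C P^{\infty}$. We again write $V$ for the flat vector bundle on $B$ defined by our representation.

\begin{lem} \label{EulerClass}
The top Chern class of $V$ vanishes in the Chow ring of $B$, in its $K$-theory, and in $K(j)^{*}(B)$ for $1 \le j \le h$. If $b$ is sufficiently large, then $2e(V) \neq 0$ in $\MU^{*}(B)$.
\end{lem}
\begin{proof}
In the Chow ring, we have $c_{1}(\theta^{p})^{2} = p^{2}c_{1}(\theta)^{2} = 0$, since $\theta^{p^{2}}$ is trivial.

In $K$-theory, the top Chern class of $V'$ is, up to a power of the Bott element, the image of the virtual representation $\prod_{\chi \neq 1}(1-\chi^{-1})$. Every element of $(\Z/p)^{h+1}$ lies in the kernel of some non-trivial character. Hence this virtual representation has character zero, and so is zero.

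If $j \le h$, then no homomorphism $\Z_{p}^{j} \to (\Z/p)^{h+1}$ is surjective, so each is killed by some non-trivial character. By Theorem \ref{HKR}, the Euler class of $V'$ vanishes in $E_{j}$-theory, and therefore in $K(j)$-theory.

On the other hand, there is a surjection $\alpha \colon \Z_{p}^{h+2} \to G$. All summands of $V$ are non-trivial, so the value of $2e(V)$ at $\alpha$ is a unit. Hence $2e(V)$ is non-zero in $E_{h+2}^{*}(BG)$, and therefore in $\MU^{*}(BG)$. A non-zero element of $\MU^{*}(BG)$ is non-zero on some finite skeleton, by Landweber \cite{Landweber}. For large $b$, the inclusion of this skeleton factors through $B$ up to homotopy.
\end{proof}

\subsection{Realizing the Euler class}

Fix $b$ as in Lemma \ref{EulerClass}. Choose the degrees of the equations of $Y$ so large that $K_{B} \cdot C \ge b+r$ for every curve $C \subset B$. Let
\begin{equation*}
\Sigma = B \times \P^{1}, \qquad P = \P_{\Sigma}\bigl(\Oo \oplus (V \boxtimes \Oo(-2))\bigr).
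\end{equation*}
We identify $\Sigma$ with the section $\P(\Oo) \subset P$. Its normal bundle is $V \boxtimes \Oo(-2)$, and $\Oo_{P}(1)$ is trivial along it. Let $\zeta = c_{1}(\Oo_{P}(1))$, and let $\eta$ be the pullback of the point class of $\P^{1}$.

We have $P = (Y \times P_{0})/G$, where $P_{0} = \P_{\P^{1}}(\Oo \oplus (V \otimes \Oo(-2)))$, and $\Oo_{P_{0}}(1)$ is globally generated. Multiplying together the $G$-translates of a section shows that $\Oo_{P}(k)$ is globally generated whenever $\vert G \vert$ divides $k > 0$. Fix such a $k$ with $k-r-1 \ge b+r$. A general divisor in $\vert \Oo_{P}(2k) \vert$ is smooth, non-empty, and disjoint from $\Sigma$. Let
\begin{equation*}
X \to P
\end{equation*}
be the corresponding double cover inside the total space of $\Oo_{P}(k)$. Then $X$ is a smooth projective variety of dimension $b+r+1$. The preimage of $\Sigma$ consists of two disjoint copies $\Sigma_{1}$ and $\Sigma_{2}$, each with normal bundle $V \boxtimes \Oo(-2)$. Numerically, we have that
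\begin{equation} \label{Canonical}
K_{X} \equiv K_{B}+(2r-2)\eta+(k-r-1)\zeta,
\end{equation}
and all three terms are nef.

\begin{proof}[Proof of Theorem \ref{SecondTheorem}]
Let $\beta'$ be a non-zero effective class on $X$. If $K_{B} \cdot \beta' > 0$ or $\zeta \cdot \beta' > 0$, then $K_{X} \cdot \beta' \ge b+r$ by Equation \ref{Canonical}. The virtual dimension for $n = 0$ is then at most $(1-g)(b+r-2)-(b+r) < 0$, so the rational invariants vanish.

Otherwise, each non-constant component of a stable map lies over a point of $B$, and is given by a line subbundle of degree zero in the pullback of $\Oo \oplus \Oo(-2)^{\oplus r}$. It cannot lie over a point of $\P^{1}$, since $\zeta$ is ample on the fibers of $P \to \Sigma$. Hence the subbundle is $\Oo$, and the stable map lies in $\Sigma_{1}$ or $\Sigma_{2}$, where it covers a copy of $\P^{1}$ with some degree $d > 0$. The pullback of the normal bundle has no sections. Thus the moduli space consists of one or two copies of $\oM_{g,n}(\Sigma,d)$, and its virtual class is that of $\oM_{g,n}(\Sigma,d)$ capped with the Euler class of the bundle with fibers
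\begin{equation*}
V \otimes H^{1}(C,f^{*}K_{\P^{1}}).
\end{equation*}
Here $f \colon C \to \P^{1}$ is the induced map. The map $H^{1}(C,f^{*}K_{\P^{1}}) \to H^{1}(C,\omega_{C}) = \C$ is surjective, since its Serre dual sends $1$ to $df \neq 0$. Hence the bundle above has $V$ as a quotient. As $V$ is flat with finite monodromy, the Euler class is rationally zero. This proves part (1).

Let $\beta$ be the class of a copy of $\P^{1}$ in $\Sigma_{1}$. By the description above, the evaluation map identifies $\oM_{0,1}(X,\beta)$ with $\Sigma_{1}$ or with $\Sigma_{1} \sqcup \Sigma_{2}$. The obstruction bundle is $V \otimes H^{1}(\P^{1},\Oo(-2)) \cong V$. Part (2) now follows from Lemma \ref{EulerClass}.

By Theorem \ref{AB}, we have that
\begin{equation*}
\GW^{X}_{0,1,\beta} = \sum_{i=1}^{m} e(V) \cdot [\Sigma_{i} \to X],
\end{equation*}
where $m$ is one or two. Cap this class with the cobordism Chern class of $\Oo_{\P^{1}}(1)$ and push forward to $B$. The result is $m \cdot e(V) \cap [B]$, which is non-zero by Lemma \ref{EulerClass} and Poincar\'e duality in complex cobordism. This proves part (3).
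\end{proof}

\appendix

\section{Finiteness statements} \label{Appendix}

The arguments of this section follow Sullivan's method \cite{Sullivan} of classifying manifolds up to finite ambiguity by rational invariants. We include proofs since our manifolds are not simply connected. The notation is that of Sections \ref{K3Section} and \ref{ProofSection}.

\begin{lem} \label{HomotopyEquivalences}
For every $w$ in a finite index subgroup of $O(\Lambda)$, there is a homotopy self-equivalence of $X$ which acts on $H^{*}(X;\Q)$ by $w \otimes 1$.
\end{lem}
\begin{proof}
Let $O$ be the isometry group of $H^{2}(S;\Z)$. Let $\Hh$ be the monoid of orientation-preserving self-equivalences of $S$, and let $\Hh_{0} \subset \Hh$ consist of those which act trivially on cohomology. Since $S$ is a closed simply connected four-manifold, the map $\pi_{0}\Hh \to O$ is surjective with finite kernel \cite{CochranHabegger}. The higher homotopy groups of $\Hh$ are finitely generated, since $S$ is a simply connected finite complex. We therefore have a fibration
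\begin{equation*}
B\Hh_{0} \to B\Hh \to K(O,1)
\end{equation*}
whose fiber is connected, with finite fundamental group and finitely generated higher homotopy groups.

Let $\rho \colon \RP^{\infty} \to K(O,1)$ classify the action of $\iota$. A lift of $\rho$ to $B\Hh$ is a fibration over $\RP^{\infty}$ with fiber $S$, together with an identification of its local system of second cohomology groups with $\rho$. The lifts to any fixed stage of the Moore-Postnikov tower fall into finitely many homotopy classes. Indeed, at the first stage they are the splittings of an extension of $\Z/2$ by a finite group. At the $i^{\text{th}}$ stage for $i \ge 2$, the lifts of a given class are acted on transitively by $H^{i}(\Z/2;\pi_{i}B\Hh_{0})$, which is finite. Consequently, the restrictions to $\RP^{6}$ of the lifts of $\rho$ form a finite set of homotopy classes.

The group $O(\Lambda)$ commutes with $\iota^{*}$, so it acts on this finite set by changing the identification of the local system. Consider the class of the bundle $(S \times S^{6})/(\Z/2) \to \RP^{6}$. Its stabilizer has finite index, and each $w$ in the stabilizer is induced by a fiber homotopy self-equivalence of this bundle.

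Now pull back along a map $B \to \RP^{6}$ classifying the cover $Y \to B$. We obtain a self-equivalence of $X$, whose lift to $S \times Y$ is a family of self-equivalences of $S$ pulled back along $Y \to S^{6}$. The latter map is null-homotopic, so the lift acts on cohomology by $w \otimes 1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Diffeos}]
Let $\mathcal{G}$ be the group of homotopy classes of self-equivalences of $X$ which act on $H^{*}(X;\Q)$ by $w \otimes 1$ for some $w \in O(\Lambda)$. By Lemma \ref{HomotopyEquivalences}, it suffices to show that the classes represented by diffeomorphisms have finite index in $\mathcal{G}$. The cosets of this subgroup inject into the smooth structure set $\mathcal{S}(X)$.

The manifold $X$ is closed and oriented of dimension eight, with fundamental group $\Z/2$. The Whitehead group of $\Z/2$ and the oriented surgery group $L_{9}(\Z[\Z/2])$ both vanish, so by the surgery exact sequence the normal invariant
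\begin{equation*}
\mathcal{S}(X) \to [X,G/O]
\end{equation*}
is injective \cite[Chapters 10 and 13A]{Wall}. Here $G/O$ is the usual classifying space of surgery theory. The map $[X,G/O] \to \widetilde{KO}(X)$ has finite fibers, since the stable homotopy groups of spheres are finite in positive degrees. Up to sign, it sends the normal invariant of $h \in \mathcal{G}$ to $(h^{-1})^{*}TX-TX$. As $h$ fixes the rational Pontryagin classes of $X$, this element lies in the torsion subgroup of $\widetilde{KO}(X)$, which is finite. Hence $\mathcal{G}$ has finite image in $\mathcal{S}(X)$.
\end{proof}

\begin{lem} \label{Bundles}
Over a closed manifold $M$, there are only finitely many isomorphism classes of smooth principal $PU(n)$-bundles with given rational characteristic classes.
\end{lem}
\begin{proof}
Choose integral classes which freely generate $H^{*}(BPU(n);\Q)$. They define a map from $BPU(n)$ to a product of Eilenberg-MacLane spaces whose homotopy fiber has finite homotopy groups. The rational characteristic classes leave finitely many possibilities for the pullbacks of these integral classes to $M$. By obstruction theory, each possibility has finitely many lifts to $BPU(n)$.
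\end{proof}

\begin{lem} \label{AlmostComplex}
Let $M$ be a closed oriented manifold of dimension $2n \ge 4$ with $H^{1}(M;\Q) = 0$. There are only finitely many homotopy classes of almost complex structures on $M$ which induce its orientation and have given rational Chern classes.
\end{lem}
\begin{proof}
As before, we may fix the integral Chern classes. Consider the map
\begin{equation*}
BU(n) \to BSO(2n) \times \prod_{\substack{i \le n \\ i \text{ odd}}} K(\Z,2i)
\end{equation*}
given by the underlying real bundle and the odd Chern classes. Modulo decomposables, the Pontryagin class $p_{i}$ is $\pm 2c_{2i}$ and the Euler class is $c_{n}$. Hence, on rational homotopy groups, this map is an isomorphism below degree $2n$ and is injective in degree $2n$. Both sides have no rational homotopy in odd degrees. It follows that the homotopy groups of the fiber are finite in all degrees $i \le 2n$ other than $2n-1$.

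By Poincar\'e duality, we have $H^{2n-1}(M;\Q) = 0$. Hence all of the groups which classify lifts of a given map from $M$ are finite, and there are finitely many lifts up to homotopy. Every almost complex structure under consideration arises from one of these lifts.
\end{proof}

\end{document}
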